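\documentclass[12pt]{article}
\usepackage{amssymb, amsmath, amsthm}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\NN}{{\mathbb N}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\UU}{{\mathcal U}}
\newcommand{\Lie}{{\rm Lie}}
\newcommand{\rk}{{\rm rk}\,}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem*{rem}{Remark}
\newtheorem*{defn}{Definition}

\begin{document}

\title{\textbf{On deciding which simply-connected \\ $n$-manifolds are hypersurfaces}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For each $n\ge 6$, no algorithm decides whether a smooth,
simply-connected, closed $n$-manifold can be embedded into
$\RR^{n+1}$. The same is true when $\RR^{n+1}$ is replaced by any
fixed compact $(n+1)$-manifold. The bound on $n$ is sharp, since
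embeddability into $\RR^{n+1}$ is decidable for such manifolds when
$n\le 5$.
\end{abstract}

\section{Introduction and some preliminaries}
\label{section:intro}

A theorem of Nabutovsky and Weinberger [NW] provides an algorithm
which tells whether two simply-connected, closed manifolds of
dimension at least $5$ are diffeomorphic. Much less is known about
algorithms for embeddings. Manin and Weinberger [MW, Sections 1.1
and 1.2] leave open the following problem:

\textit{Is there an algorithm which decides whether a given closed
manifold can be embedded into a given Euclidean space?}

\medskip
{\bf Known results.}

(i) Embeddability into $\RR^N$ is decidable in the metastable range
$2N\ge 3n+3$, where $n$ is the dimension of the manifold ([CKV], see
also [MW]).

(ii) Smooth embeddability of $n$-manifolds \textit{with boundary}
into $\RR^N$ is undecidable when $N-n$ is positive and even and
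$11n\ge 10N+1$ [MW]. The examples are PL embeddable, and it is
explained in [MW] that the method cannot reach closed manifolds.

(iii) PL embeddability of simplicial complexes into $\RR^N$, $N\ge 5$,
is undecidable in codimensions $0$ and $1$ [MTW]. This rests on the
unrecognizability of spheres, and hence on the fundamental group.

(iv) For closed, simply-connected manifolds, undecidability is
asserted in [NW] when the target is allowed to be a general
manifold. This says nothing about a Euclidean target.

\medskip
We show that the answer to the problem is negative, already for
simply-connected manifolds and in codimension $1$. Moreover the
target may be any compact manifold fixed in advance. Manifolds are
presented to an algorithm by smooth triangulations, and a
\textit{topological embedding} of a closed manifold is any
continuous injection.

\medskip
\textbf{Theorem~\ref{thm:main}.} \textit{Let $n\ge 6$, let $W$ be a
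compact, connected topological $(n+1)$-manifold, and let
$S\subset\NN$ be recursively enumerable. There is a computable
sequence $M_0,M_1,\ldots$ of smooth, simply-connected, closed
$n$-manifolds such that}

\textit{(a) if $t\in S$, then $M_t$ embeds smoothly into $\RR^{n+1}$;}

\textit{(b) if $t\notin S$, then $M_t$ has no topological embedding
into $W$.}

\textit{All the $M_t$ are stably parallelizable, embed smoothly into
$\RR^{n+2}$, and have the homology of $\#r(S^2\times S^{n-2})$, with
$r$ independent of $t$.}

\medskip
Take $S$ to be non-recursive. Since $\RR^{n+1}$ embeds into $W$, it
follows that embeddability into $W$ is undecidable. This holds for
topological and for locally flat embeddings, and also for smooth or
PL embeddings if $W$ has such a structure. The choice $W=S^{n+1}$
gives the statement for $\RR^{n+1}$. Classical results show that the
dimension cannot be lowered:

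\medskip
\textbf{Proposition~\ref{prop:low}.} \textit{For $n\le 5$ it is
decidable whether a smooth, simply-connected, closed $n$-manifold
embeds, smoothly or topologically, into $\RR^{n+1}$.}

\begin{rem}
For $n=6$ the manifolds $M_t$ belong to the class of spin manifolds
with torsion-free homology which Wall classified. A manifold of this
class embeds smoothly into $\RR^8$ exactly when $p_1=0$ [Wa2]. By
Theorem~\ref{thm:main} there is no effective criterion for $\RR^7$.
The difficulty lies in the cubic form on $H^2$, which need not vanish
for a hypersurface, as $S^2\times S^2\times S^2\subset\RR^7$ shows.
For $n\ge 7$ the cohomology ring of $M_t$ does not depend on $t$.
\end{rem}

Theorem~\ref{thm:main}~(b) also shows that for $n\ge 6$ no compact
$(n+1)$-manifold contains all smooth, simply-connected, closed
$n$-manifolds. Ding, Wang and Yao [DWY] proved this for composite $n$
other than the powers of $2$, and expected it for all $n\ge 5$.

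\medskip
\textbf{Plan of the paper and a sketch of the argument.}

In Section~\ref{section:links} we attach a tensor $\tau(L)$ of order
$n-3$ to each framed link $L$ of codimension $3$ in $S^n$.
Proposition~\ref{prop:embed} says that if $\tau(L)$ vanishes on two
complementary sublattices, then surgery on a fixed multiple of $L$
gives a hypersurface of $\RR^{n+1}$. The proof uses the rational
classification of links, due to Haefliger and to Crowley, Ferry and
Skopenkov.

In Section~\ref{section:obstr}, Proposition~\ref{prop:obstr} gives a
much weaker condition on $\tau(L)$ which is necessary for an
embedding into $W$. It extends the cup product obstruction of [DWY,
Proposition 2.1] to higher order products and keeps track of
integrality.

In Section~\ref{section:generic}, Proposition~\ref{prop:generic}
produces a family of tensors for which both conditions are equivalent
to the solvability of a given Diophantine system. Unwanted solutions
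of the necessary condition are excluded by a parameter count, a
technique used in [DWY, Section 3]. Hilbert's tenth problem enters
homotopy theory in other ways in [NW], [CKMVW] and [MW].

Section~\ref{section:main} combines the three propositions, and
Section~\ref{section:low} treats $n\le 5$.

\medskip
{\bf Preliminaries on tensors.} In Sections 1--5 we fix $n\ge 6$ and
put
$$q=n-3\ge 3.$$
Let $U$ be a finite dimensional vector space over $\QQ$. An element
of $U^{\otimes q}$ is also regarded as a $q$-multilinear function on
$U^*$. It \textit{vanishes on} $A\subset U^*$ if it is zero whenever
all its arguments lie in $A$. Grade the tensor algebra of $U$ by
placing $U$ in degree $1$, and let $[a,b]=ab-(-1)^{|a||b|}ba$. We
write $\Lie_k(U)\subset U^{\otimes k}$ for the span of the iterated
brackets of $k$ vectors. If $X$ is a finite wedge of $2$-spheres,
there is a natural isomorphism
$$\pi_{k+1}(X)\otimes\QQ\cong \Lie_k(H_2(X;\QQ)),$$
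which takes Whitehead products to brackets, up to signs depending
only on the degrees (cf. [FHT], Section 24).

Define $c:U^{\otimes q}\to U^{\otimes q}$ by
$c(v_1v_2\cdots v_q)=(-1)^{q-1}v_2\cdots v_qv_1$. Then $c^q=1$. Put
$C=1+c+\cdots+c^{q-1}$. For $v_1,\ldots,v_q\in U$ we call
$$\langle v_1,\ldots,v_q\rangle
=C\big([\ldots[[v_1,v_2],v_3],\ldots,v_{q-1}]\,v_q\big)$$
a \textit{tree}. This is a graded version of the tree diagrams used
for Milnor's link invariants (cf. [HM]). A tree is multilinear in its
entries and symmetric in $v_1,v_2$. Hence
$\langle G,v_3,\ldots,v_q\rangle$ is defined for each $G$ in the
symmetric square ${\rm Sym}^2U$.

\begin{lem}
\label{lem:tree}
(a) Each tree can be written as $\sum_i v_i\otimes P_i$ with
$P_i\in\Lie_{q-1}(U)$ and $\sum_i[v_i,P_i]=0$.

(b) Let $\eta_1,\ldots,\eta_J\in U$ be linearly independent, with
span $U_0$. Suppose that $G_1,\ldots,G_D\in{\rm Sym}^2U$ have
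linearly independent images in ${\rm Sym}^2(U/U_0)$. Then the
$D\binom{J}{q-2}$ tensors
$\langle G_d,\eta_{i_3},\ldots,\eta_{i_q}\rangle$, $i_3<\cdots<i_q$,
are linearly independent.
\end{lem}

\begin{proof}
(a) By naturality we may assume that $v_1,\ldots,v_q$ is a basis of
$U$. The operator $C$ kills graded commutators, so
$C([a,b]d)=C(a[b,d])$. Repeated use of these two facts writes the
tree $\theta$, for each $i$, as $C(v_iP_i)$, where $\pm P_i$ is an
iterated bracket of the other $v_j$. The monomials of $C(v_iP_i)$
which begin with $v_i$ add up to $v_iP_i$. Hence
$\theta=\sum_iv_iP_i$, and $\sum_i[v_i,P_i]=(1-c)\theta=0$.

(b) Choose $y_j\in U^*$ with $\eta_i(y_j)=\delta_{ij}$, and let
$x,x'\in U^*$ annihilate $U_0$. Evaluate
$\langle v,v',\eta_{i_3},\ldots,\eta_{i_q}\rangle$ on
$(x,x',y_{j_3},\ldots,y_{j_q})$, where $j_3<\cdots<j_q$. A monomial
can contribute only if the $\eta$'s occupy its last $q-2$ places. So
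the value is $0$ unless $i_k=j_k$ for all $k$, and in that case it is
$v(x)v'(x')+v'(x)v(x')$. As $x$ and $x'$ vary, these values determine
the image of $vv'$ in ${\rm Sym}^2(U/U_0)$. The claim follows by
linearity.
\end{proof}

\section{Surgery on framed links and construction of embeddings}
\label{section:links}

A \textit{framed link} is an orientation-preserving smooth embedding
of $r$ ordered, disjoint copies of $S^{n-3}\times D^3$ into $S^n$.
Two components can be \textit{fused} by a framed connected sum along
an arc. As the codimension is $3$, the complement is simply-connected
and the result does not depend on the arc. Likewise the result of
fusing several components does not depend on the order. The sum
$L+L'$ is formed by placing $L$ and $L'$ in disjoint balls and fusing
corresponding components. The isotopy classes then form a finitely
generated abelian group $\LL$ ([Ha1], [Ha2], see also [CFS]).

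For $I\subset\{1,\ldots,r\}$, let $\pi_I$ be the endomorphism of
$\LL$ which keeps the components in $I$ and replaces the others by a
distant trivial framed link. Let $\UU=\bigcap_i\ker\pi_{\{i\}}$ be the
subgroup of links all of whose components are trivial framed knots.

Attaching $(n-2)$-handles to $D^{n+1}$ along $L$ gives a manifold
$T_L\simeq\bigvee_rS^{n-2}$. Its boundary $M_L$ is simply-connected
and has the homology of $\#r(S^2\times S^{n-2})$. The handles give a
basis $h_1,\ldots,h_r$ of $H_{n-2}(M_L)\cong H_{n-2}(T_L)$. The
meridian spheres give the dual basis $e_1,\ldots,e_r$ of $H_2(M_L)$
under the intersection pairing. Using these bases we identify
$H_2(M_L;\QQ)$ with $V=\QQ^r$, and $H_{n-2}(M_L)$ with the lattice
$H=\ZZ^r\subset V^*$. The stable tangent bundle of $T_L$ defines a
homomorphism
$$o:\LL\to\pi_{n-3}(SO)^r,$$
which vanishes on $\UU$.

Let $X$ be the wedge of the meridians. Its inclusion into the
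complement of $L$ is $(n-2)$-connected by Alexander duality. So the
$i$-th \textit{longitude}, that is, the push-off of the $i$-th
component given by the framing, has a class
$\lambda_i\in\pi_{n-3}(X)\otimes\QQ=\Lie_{q-1}(V)$. Put
$$\tau(L)=\sum_{i=1}^r e_i\otimes\lambda_i\in V^{\otimes q}.$$
The longitudes of a sum are the connected sums of the longitudes, so
$\tau$ is a homomorphism. The tensor $\tau(\pi_IL)$ is obtained from
$\tau(L)$ by setting $e_i=0$ for $i\notin I$.

The pair $(M_L,X)$ is $(n-3)$-connected. The $i$-th longitude bounds
a disc in $M_L$ parallel to the core of the $i$-th handle. Hence the
composition
\begin{equation}
\lambda:H_{n-2}(M_L)\cong\pi_{n-2}(M_L,X)
\stackrel{\partial}{\longrightarrow}\pi_{n-3}(X)
\longrightarrow\Lie_{q-1}(V)
\label{eq:lambda}
\end{equation}
takes $h_i$ to $\lambda_i$. A diffeomorphism $M_L\to M_{L'}$ can be
homotoped so as to carry one wedge of meridians into the other.
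Therefore $\tau(L)$, as a multilinear function on $H_{n-2}(M_L)$,
depends only on the oriented manifold $M_L$.

We need two known facts. Here $G_3$ is the space of degree one
self-maps of $S^2$.

\begin{thm}
\label{thm:links}
(a) (cf. [Ha1], Section 5) On the group of framed knots
$S^{n-3}\times D^3\subset S^n$, the homomorphism to
$\pi_{n-3}(SO)\oplus\pi_{n-3}(G_3)$ has finite kernel. Its first
coordinate is $o$, and its second is given by the inclusion of
$S^{n-3}\times S^2$ into the knot complement, which is homotopy
equivalent to $S^2$.

(b) (cf. [Ha2], Theorem 1.3, and [CFS], Lemma 1.3) Let $E$ be the
group of unframed links of $r$ unknotted $(n-3)$-spheres in $S^n$.
The longitudes of the trivial framings identify $E\otimes\QQ$ with
the space of all $(\lambda_1,\ldots,\lambda_r)\in\Lie_{q-1}(V)^r$
such that $\sum_i[e_i,\lambda_i]=0$ and $\lambda_i$ has no term
$e_i^{\otimes(q-1)}$.
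\end{thm}

Part (a) follows from Haefliger's description of the framed knot
group as a homotopy group of the triad $(G;SO,G_3)$, since the
homotopy groups of the stable space $G$ are finite.

\begin{lem}
\label{lem:finite}
(a) The group $\Phi=\ker\tau\cap\ker o\subset\LL$ is finite.

(b) Let $\sigma\in V^{\otimes q}$ be a linear combination of trees
which has no term $e_i^{\otimes q}$. Then a positive multiple of
$\sigma$ lies in $\tau(\UU)$.
\end{lem}

\begin{proof}
Forgetting the framings maps $\UU$ onto $E$. A link $L$ in the kernel
is split, so $L=\sum_i\pi_{\{i\}}L=0$. Thus $\UU\cong E$, and (b)
follows from Theorem~\ref{thm:links}~(b) and
Lemma~\ref{lem:tree}~(a).

Let $L\in\Phi$. Then each $\pi_{\{i\}}L$ lies in $\Phi$. The
evaluation $\pi_{n-3}(G_3)\to\pi_{n-3}(S^2)$ takes the invariant of a
framed knot to its longitude, and it has finite kernel because
$\pi_{n-1}(S^2)$ is finite. So $\pi_{\{i\}}L$ has finite order by
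Theorem~\ref{thm:links}~(a). The link $L-\sum_i\pi_{\{i\}}L$ lies in
$\UU\cap\ker\tau$ and has finite order by
Theorem~\ref{thm:links}~(b). Hence $\Phi$ is a torsion subgroup of a
finitely generated abelian group.
\end{proof}

\begin{lem}
\label{lem:slide}
For each basis $h_1',\ldots,h_r'$ of $H$ of determinant $1$, there is
a homomorphism $g:\LL\to\LL$ with the following property. For every
$L$ there is an orientation-preserving diffeomorphism
$T_{g(L)}\to T_L$ which takes the class of the $i$-th handle to
$h_i'$.
\end{lem}

\begin{proof}
Elementary matrices generate ${\rm SL}_r(\ZZ)$, so it is enough to
treat the replacement of $h_i$ by $h_i\pm h_j$. Let $g$ be the
corresponding handle slide. It adds a parallel copy $L_j^+$ of the
$j$-th component, reverses it if necessary, and fuses it with the
$i$-th component $L_i$.

A parallel copy of a fusion is the fusion of parallel copies, and
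reversal also commutes with fusion. So $g(L+K)$ and $g(L)+g(K)$ both
arise from the distant union of $L\cup L_j^+$ and $K\cup K_j^+$ by
fusing $L_k$ with $K_k$ for $k\ne i$, and fusing
$L_i,K_i,L_j^+,K_j^+$ into one component. They differ only in the
order of the fusions, and hence they are equal.
\end{proof}

The next construction is familiar for $3$-manifolds in $S^4$ (cf.
[GL]).

\begin{lem}
\label{lem:ambient}
If $L$ is the union of two sublinks, each of which is a trivial
framed link, then $M_L$ embeds smoothly into $\RR^{n+1}$. If
$L\in\UU$, then $M_L$ embeds smoothly into $\RR^{n+2}$.
\end{lem}

\begin{proof}
A trivial framed link in $S^n\times\{0\}$ is the attaching region of
disjoint handles $D^{n-2}\times D^3$ embedded in
$S^n\times[0,\infty)$. Take such handles for the first sublink, and
take handles in $S^n\times(-\infty,0]$ for the second. Remove the
attaching regions from $S^n\times\{0\}$, add the parts
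$D^{n-2}\times S^2$ of all handles, and round the corners. This gives
a copy of $M_L$ in $S^n\times\RR\subset\RR^{n+1}$. For $L\in\UU$ do
the same in $S^n\times\RR^2$, using a different ray from the origin
of $\RR^2$ for each component.
\end{proof}

\begin{prop}
\label{prop:embed}
Let $N$ be the order of $\Phi$. Suppose that $L\in\UU$ and that
$H=A\oplus B$, where $\tau(L)$ vanishes on $A$ and on $B$. Then
$M_{NL}$ embeds smoothly into $\RR^{n+1}$.
\end{prop}

\begin{proof}
Choose a basis $\{h_i'\}$ of $H$ of determinant $1$ such that the
$h_i'$ with $i\in I$ span $A$ and those with $i$ in the complement
$I'$ span $B$. Let $g$ be given by Lemma~\ref{lem:slide}, and put
$K=g(L)$. Since $T_K\cong T_L$ is stably parallelizable, $o(K)=0$.
By the invariance of $\tau$ we have
$\tau(\pi_IK)=\tau(\pi_{I'}K)=0$. So $\pi_IK$ and $\pi_{I'}K$ lie in
$\Phi$, and therefore $\pi_I(NK)=\pi_{I'}(NK)=0$. By
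Lemma~\ref{lem:ambient}, $M_{NK}$ embeds into $\RR^{n+1}$. Finally
$NK=g(NL)$, so $M_{NK}\cong M_{NL}$.
\end{proof}

\section{An obstruction for embeddings into a fixed manifold}
\label{section:obstr}

\begin{defn}
Let $\beta\ge 0$ be an integer. A tensor in $V^{\otimes q}$ is
\textit{$\beta$-small} if it lies in a two-sided ideal of the tensor
algebra generated by at most $\beta$ homogeneous elements, each of
degree at least $2$ and at most $q-2$. (For $q=3$ only $0$ is
$\beta$-small.)

A tensor $\sigma\in V^{\otimes q}$ is \textit{$\beta$-admissible} if
there are linear maps $\varphi,\psi:V\to V$ with integer matrices
such that

(i) $\varphi-\psi$ has rank at least $r-\beta$ modulo every prime,

(ii) $\varphi^{\otimes q}\sigma-\psi^{\otimes q}\sigma$ is
$\beta$-small.
\end{defn}

Admissibility is not affected when $\sigma$ is multiplied by a
non-zero scalar.

\begin{prop}
\label{prop:obstr}
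For each compact, connected topological $(n+1)$-manifold $W$ there is
an integer $\beta$, independent of $r$, with the following property.
If $M_L$ has a topological embedding into $W$, then $\tau(L)$ is
$\beta$-admissible.
\end{prop}

\begin{proof}
Write $M=M_L$. After doubling $W$ we may assume that it is closed.
Since $M$ is simply-connected, we may pass to the orientation cover
and assume that $W$ is oriented. Choose $\beta$ so that $H^3(W;\ZZ)$
is generated by $\beta$ elements and $\dim H_*(W;\QQ)\le\beta$.

In an ambient manifold of dimension at least $5$, every codimension
$1$ embedding of a manifold can be approximated by locally flat ones
[AC]. A locally flat copy of $M$ is two-sided, and so it has a
bicollar [Br]. Thus we may assume $M\times[0,1]\subset W$, with
$W_0=W\setminus(M\times(0,1))$ a compact manifold. It may be
disconnected.

Replace $W_0$ by a homotopy equivalent finite complex, and collapse
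its whole $1$-skeleton to a point. The resulting complex $Z$ is
simply-connected, $H^2(Z;\ZZ)\to H^2(W_0;\ZZ)$ is onto, and
$H_j(Z)\cong H_j(W_0)$ for $j\ge 3$. Let $i_0,i_1:M\to Z$ be given by
the two ends of the bicollar. We note three facts.

(A) $i_{0*}[M]=i_{1*}[M]$, because the difference of the two ends
bounds $W_0$.

(B) The cokernel of $i_0^*-i_1^*:H^2(Z;\ZZ)\to H^2(M;\ZZ)$ is
generated by $\beta$ elements. Indeed it embeds into $H^3(W;\ZZ)$, by
the exact sequence
$$H^2(W_0;\ZZ)\to H^3(W,W_0;\ZZ)\cong H^2(M;\ZZ)\to H^3(W;\ZZ).$$

(C) $\sum_{j=4}^{n-3}\dim H_j(Z;\QQ)\le\beta$. Indeed
$H_{j+1}(W,W_0)\cong H_j(M)=0$ for these $j$, so $H_j(W_0)\to H_j(W)$
is injective.

We now use minimal Lie models (cf. [FHT], Sections 22 and 24). The
model of a simply-connected finite complex is a free graded Lie
algebra with a differential $\partial$ of degree $-1$. Its generators
of degree $j-1$ form a basis of the reduced rational homology in
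degree $j$, and $\partial$ of each generator is decomposable. A
continuous map is represented by a morphism of models whose linear
part is the induced map on homology. In the model of $M$, the
differential on $H_{n-2}(M;\QQ)$ is the map $\lambda$ of
(\ref{eq:lambda}), up to a sign which we may ignore.

Regard the model of $Z$ as a subspace of the tensor algebra on its
generators. Let $U=H_2(Z;\QQ)$ be the span of the generators of
degree $1$, and let $p$ be the projection onto the tensor algebra of
$U$ which kills all other generators. For a generator
$y\in H_j(Z;\QQ)$ with $3\le j\le n-3$, the element $p\partial y$ has
degree $j-2\le q-2$. It is zero when $j=3$, since $\partial y$ is
decomposable. Let $\mathfrak I$ be the two-sided ideal generated by
these elements. By (C) it has at most $\beta$ generators, of degrees
between $2$ and $q-2$.

Let $F_\nu$ represent $i_\nu$, $\nu=0,1$, and let
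$x\in H_{n-2}(M;\QQ)$. Then $F_\nu(x)-i_{\nu*}x$ is a linear
combination of words of total degree $n-3$, each with at least two
letters. Consider one such word. If all its letters lie in $U$, it is
a cycle. If two of its letters lie outside $U$, it is killed by
$p\partial$. If exactly one letter $y$ lies outside $U$, then
$y\in H_j(Z;\QQ)$ with $3\le j\le n-3$, and $p\partial$ takes the
word into $\mathfrak I$. Since $\partial F_\nu=F_\nu\partial$, we
obtain
\begin{equation}
(i_{\nu*})^{\otimes(q-1)}\lambda(x)\equiv p\partial(i_{\nu*}x)
\pmod{\mathfrak I}.
\label{eq:model}
\end{equation}

For $a\in H^2(Z;\QQ)$, apply (\ref{eq:model}) to
$x=i_\nu^*a\cap[M]$. Then $i_{\nu*}x=a\cap i_{\nu*}[M]$, so by (A)
the right side does not depend on $\nu$. Up to a fixed sign,
$x=\sum_k a(i_{\nu*}e_k)h_k$, so the left side is the contraction of
$(i_{\nu*})^{\otimes q}\tau(L)$ with $a$ in the first factor. As $a$
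is arbitrary,
\begin{equation}
(i_{0*})^{\otimes q}\tau(L)-(i_{1*})^{\otimes q}\tau(L)\in\mathfrak I.
\label{eq:ideal}
\end{equation}

Choose $a_1,\ldots,a_r\in H^2(Z;\ZZ)$ whose images generate the image
of $i_0^*-i_1^*$. They define a map $a:U\to\QQ^r=V$. Put
$\varphi=a\circ i_{0*}$ and $\psi=a\circ i_{1*}$. The transpose of
$\varphi-\psi$ has the cokernel described in (B), which gives (i).
Applying $a^{\otimes q}$ to (\ref{eq:ideal}) gives (ii).
\end{proof}

\section{Generic tensors and Diophantine equations}
\label{section:generic}

The aim of this section is the following algebraic statement.

\begin{prop}
\label{prop:generic}
Let $S\subset\NN$ be recursively enumerable and let $\beta\ge 0$. For
some $r$ there are $\sigma',\sigma''\in V^{\otimes q}$, both linear
combinations of trees with no term $e_i^{\otimes q}$, such that the
tensors $\sigma_t=\sigma'+t\sigma''$, $t\in\NN$, have the following
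properties.

(a) If $t\in S$, then $H=A\oplus B$ with $\sigma_t$ vanishing on $A$
and on $B$.

(b) If $\sigma_t$ is $\beta$-admissible, then $t\in S$.
\end{prop}

We begin with two lemmas on pairs of linear maps.

\begin{lem}
\label{lem:pencil}
Let $f,g:U\to U'$ be linear maps over $\QQ$ and let $J\ge 1$. Then
either there are $x_1,\ldots,x_J\in U$ such that the $2J$ vectors
$fx_i,gx_i$ are linearly independent, or $\rk(af+bg)<2J$ for some
coprime integers $a,b$.
\end{lem}

\begin{proof}
Suppose that the first alternative fails. Take a maximal family
$x_1,\ldots,x_k$ with the $fx_i,gx_i$ independent, so that $k<J$.
Divide $U'$ by the span of these $2k$ vectors, and denote the induced
maps by $\bar f,\bar g$. Then $\bar fx$ and $\bar gx$ are dependent
for every $x$. If $\rk\bar f\le 1$, then $\rk f\le 2k+1<2J$.
Otherwise write $\bar gx=\mu(x)\bar fx$ for $x\notin\ker\bar f$. If
$\bar fx$ and $\bar fx'$ are independent, then
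$\mu(x)=\mu(x+x')=\mu(x')$. It follows that $\mu$ is constant and
$\bar g=\mu\bar f$. So $\rk(g-\mu f)\le 2k$.
\end{proof}

\begin{lem}
\label{lem:integer}
Let $f,g$ be integer matrices with $\rk(af+bg)<k$ for some coprime
integers $a,b$. If $f$ has rank at least $k$ modulo every prime, then
$\rk(g-zf)<k$ for some integer $z$.
\end{lem}

\begin{proof}
Modulo a prime dividing $b$, the matrix $af+bg$ would have the same
rank as $f$. This is impossible, since reduction cannot increase the
rank. Hence $b=\pm1$.
\end{proof}

\textbf{Proof of Proposition~\ref{prop:generic}.}

By the Davis--Putnam--Robinson--Matiyasevich theorem [Ma], $S$ is the
set of those $t\in\NN$ for which a certain polynomial equation with
parameter $t$ has an integer solution. Introducing new unknowns for
$t$ and for the monomials, we rewrite this equation as a system
$$f_1(z)=\cdots=f_K(z)=0,\qquad z=(z_1,\ldots,z_s)\in\ZZ^s,\quad s\ge 2.$$
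Here $f_1=z_1-t$, and the other $f_k$ have degree at most $2$ and do
not involve $t$. Put $z_0=1$ and write
$f_k=\sum_{i,j=0}^s c_{kij}z_iz_j$.

Let $m$ be a large integer and $r=(s+1)m$. Label the basis of $V$ as
$w_j(\alpha)$, where $0\le j\le s$ and $1\le\alpha\le m$. We also
write $w_j:\QQ^m\to V$ for the inclusion of the $j$-th block. For
$\alpha\ne\alpha'$ define elements of ${\rm Sym}^2V$ by
$$P_j(\alpha,\alpha')=w_0(\alpha)w_j(\alpha')-w_j(\alpha)w_0(\alpha'),
\qquad
Q_k(\alpha,\alpha')=\sum_{i,j}c_{kij}\,w_i(\alpha)w_j(\alpha').$$
Consider the finite list of all tensors
\begin{equation}
\langle P_j(\alpha,\alpha'),v_3,\ldots,v_q\rangle,\qquad
\langle Q_k(\alpha,\alpha'),w_0(\gamma_3),\ldots,w_0(\gamma_q)\rangle,
\label{eq:list}
\end{equation}
where $v_3,\ldots,v_q$ are arbitrary basis vectors of $V$. Let $\ell$
be the length of the list. For $\rho\in\CC^\ell$, let
$\sigma_t(\rho)$ be the linear combination of the list with
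coefficients $\rho$. It is an affine function of $t$. It has no term
$e_i^{\otimes q}$, because $\alpha\ne\alpha'$. We shall take
$\sigma_t=\sigma_t(\rho)$ for a suitable $\rho\in\ZZ^\ell$.

\medskip
(a) Let $z$ be an integer solution of the system. Regard the
$w_j(\alpha)$ as coordinates on $H$, and put
$$A=\{w_j(\alpha)=z_jw_0(\alpha)\ \hbox{for all}\ j,\alpha\},\qquad
B=\{w_0(\alpha)=0\ \hbox{for all}\ \alpha\}.$$
Then $H=A\oplus B$. Each $P_j(\alpha,\alpha')$ restricts to zero on
$A$ and on $B$. On $A$ the form $Q_k(\alpha,\alpha')$ restricts to
$f_k(z)w_0(\alpha)w_0(\alpha')=0$, and on $B$ the form $w_0(\gamma_3)$
is zero. So every tensor in (\ref{eq:list}) vanishes on $A$ and on
$B$. This proves (a) for every $\rho$.

\medskip
(b) Put
$$J=\Big\lfloor\frac{m-\beta}{8(s+1)}\Big\rfloor,\qquad
\Delta=1+2r^2+\beta(q+1)r^{q-2}.$$
Since $q\ge3$, we have $\Delta=O(m^{q-1})$, while
$\binom J2\binom J{q-2}$ grows like $m^q$. Fix $m$ so large that
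$J\ge q$ and
\begin{equation}
\binom J2\binom J{q-2}>\Delta.
\label{eq:large}
\end{equation}

To choose $\rho$ we work over $\CC$. Let $\mathcal E$ be the set of
complex $\beta$-small tensors. To describe an element of
$\mathcal E$, we give each of the generators of the ideal, together
with a cofactor for each of the at most $q$ positions in which that
generator can stand. Each generator and each cofactor has at most
$r^{q-2}$ coefficients. So $\mathcal E$ is a constructible set of
dimension at most $\beta(q+1)r^{q-2}$.

For $t\in\CC$ and complex $r\times r$ matrices $\varphi,\psi$, let
$R(t,\varphi,\psi)$ be the rank of the linear map
$\rho\mapsto(\varphi^{\otimes q}-\psi^{\otimes q})\sigma_t(\rho)$.
Consider the constructible set of all
$(t,\varphi,\psi,\varepsilon,\rho)$ with
$$R(t,\varphi,\psi)>\Delta,\qquad\varepsilon\in\mathcal E,\qquad
(\varphi^{\otimes q}-\psi^{\otimes q})\sigma_t(\rho)=\varepsilon.$$
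The quadruple $(t,\varphi,\psi,\varepsilon)$ ranges over a set of
dimension at most $\Delta$. When it is fixed, the possible $\rho$
form an empty set or an affine subspace of codimension greater than
$\Delta$. So our set has dimension less than $\ell$, and its
projection to $\CC^\ell$ is not Zariski dense. Choose
$\rho\in\ZZ^\ell$ outside this projection.

Now let $t\in\NN$, and suppose that $\varphi,\psi$ show that
$\sigma_t$ is $\beta$-admissible. Put $\iota=\varphi-\psi$ and
$\Theta=\varphi^{\otimes q}-\psi^{\otimes q}$. By the choice of
$\rho$ we have $R(t,\varphi,\psi)\le\Delta$. In view of
(\ref{eq:large}):

\begin{quote}
$(*)$ The images under $\Theta$ of the tensors (\ref{eq:list}) span a
space of dimension less than $\binom J2\binom J{q-2}$.
\end{quote}

We extract an integer solution from $(*)$ in four steps. For a
subspace $Y\subset V$, ``modulo $Y$'' refers to images in the tensor
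or symmetric powers of $V/Y$. We use repeatedly that
$m-\beta\ge 8(s+1)J$, and that $\dim\ker\iota\le\beta$ over $\QQ$ and
modulo every prime.

\underline{Step 1}. \textit{There are $\xi_1,\ldots,\xi_J\in V$ such
that the $2J$ vectors $\varphi\xi_i,\psi\xi_i$ are independent.}

Suppose not. By Lemma~\ref{lem:pencil}, a non-trivial combination of
$\varphi$ and $\psi$, and hence one of $\iota$ and $\varphi$, has
rank less than $2J$. By Lemma~\ref{lem:integer} there is an integer
$\kappa$ such that the image $Y$ of $\varphi-\kappa\iota$ has
dimension less than $2J$. Modulo $Y$ we have $\varphi=\kappa\iota$
and $\psi=(\kappa-1)\iota$, so
$$\Theta=(\kappa^q-(\kappa-1)^q)\,\iota^{\otimes q}.$$
The coefficient is not zero, because $\kappa$ is an integer.

The kernel of $\iota:V\to V/Y$ has dimension less than $\beta+2J$.
After discarding fewer than $\beta+2J$ basis vectors, the remaining
ones have independent images. So there are $J$ indices $\alpha$ for
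which the $3J$ vectors
$\iota w_0(\alpha),\iota w_1(\alpha),\iota w_2(\alpha)$ are
independent modulo $Y$. Consider the tensors
$\langle P_1(\alpha,\alpha'),w_2(\gamma_3),\ldots,w_2(\gamma_q)\rangle$
with $\alpha<\alpha'$ and $\gamma_3<\cdots<\gamma_q$ among these
indices. By Lemma~\ref{lem:tree}~(b), their images under $\Theta$ are
independent modulo $Y$. This contradicts $(*)$.

\underline{Step 2}. \textit{For $\chi\in\{\varphi,\psi\}$ and
$1\le j\le s$, there are coprime integers $a,b$ with
$\rk(a\chi w_0+b\chi w_j)<4J$.}

By symmetry let $\chi=\varphi$. Let $Y$ be the span of the
$\psi\xi_i$, and let $Y'$ be the span of all $2J$ vectors of Step 1.
Apply Lemma~\ref{lem:pencil} to
$\varphi w_0,\varphi w_j:\QQ^m\to V/Y'$. The second alternative gives
the claim.

In the first alternative we get vectors $x_1,\ldots,x_J\in\QQ^m$, and
we form
$$G_{ik}=w_0(x_i)w_j(x_k)-w_j(x_i)w_0(x_k),\qquad i<k.$$
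The images of these $\binom J2$ elements under $\varphi$ are
independent modulo $Y'$. The tensors
$\langle G_{ik},\xi_{i_3},\ldots,\xi_{i_q}\rangle$,
$i_3<\cdots<i_q$, lie in the span of (\ref{eq:list}). Modulo $Y$ they
are killed by $\psi^{\otimes q}$, and their images under
$\varphi^{\otimes q}$ are independent by Lemma~\ref{lem:tree}~(b).
This contradicts $(*)$.

\underline{Step 3}. \textit{After exchanging $\varphi$ and $\psi$ if
necessary, there is $z\in\ZZ^s$ with}
\begin{equation}
\rk(\psi w_0)<4J,\qquad
\rk(\varphi w_j-z_j\varphi w_0)<4J\quad(1\le j\le s).
\label{eq:near}
\end{equation}

Suppose that $\rk(\chi w_0)\ge 4J$. Then $b\ne0$ in Step 2 for every
$j$, and therefore $\rk\chi\le m+4sJ$. This cannot hold for both
$\chi=\varphi$ and $\chi=\psi$, since
$$\rk\varphi+\rk\psi\ge\rk\iota\ge 3m-\beta>2m+8sJ.$$
So we may assume that $\rk(\psi w_0)<4J$. Then
$\varphi w_0=\iota w_0+\psi w_0$ has rank at least
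$m-\beta-4J\ge 4J$ modulo every prime. Step 2 and
Lemma~\ref{lem:integer} now give the integers $z_j$.

\underline{Step 4}. \textit{The vector $z$ solves the system.}

Let $Y$ be the sum of the images of the $s+1$ maps in
(\ref{eq:near}). Then $\dim Y<4(s+1)J$. Modulo $Y$ we have
$\psi w_0=0$ and $\varphi w_j=z_j\varphi w_0$, and the map
$\varphi w_0=\iota w_0$ has rank at least $m-\beta-\dim Y\ge 2J$. Put
$u_\alpha=\varphi w_0(\alpha)$, and choose $2J$ indices for which the
$u_\alpha$ are independent modulo $Y$. Let $\alpha<\alpha'$ run
through the first $J$ of them, and $\gamma_3<\cdots<\gamma_q$ through
the last $J$. Modulo $Y$,
$$\Theta\langle Q_k(\alpha,\alpha'),w_0(\gamma_3),\ldots,w_0(\gamma_q)\rangle
=f_k(z)\,\langle u_\alpha u_{\alpha'},u_{\gamma_3},\ldots,u_{\gamma_q}\rangle.$$
If $f_k(z)\ne0$, these tensors are independent by
Lemma~\ref{lem:tree}~(b), which contradicts $(*)$. Hence $f_k(z)=0$
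for all $k$, and $t\in S$. \hfill $\Box$

\section{Main Theorem}
\label{section:main}

\begin{thm}
\label{thm:main}
Let $n\ge 6$, let $W$ be a compact, connected topological
$(n+1)$-manifold, and let $S\subset\NN$ be recursively enumerable.
There is a computable sequence $M_0,M_1,\ldots$ of smooth,
simply-connected, closed $n$-manifolds such that

(a) if $t\in S$, then $M_t$ embeds smoothly into $\RR^{n+1}$;

(b) if $t\notin S$, then $M_t$ has no topological embedding into $W$.

All the $M_t$ are stably parallelizable, embed smoothly into
$\RR^{n+2}$, and have the homology of $\#r(S^2\times S^{n-2})$, with
$r$ independent of $t$.
\end{thm}

\begin{proof}
Let $\beta$ be the integer which Proposition~\ref{prop:obstr} assigns
to $W$, and take $r,\sigma',\sigma''$ from
Proposition~\ref{prop:generic}. By Lemma~\ref{lem:finite}~(b) there
are links $L',L''\in\UU$ and an integer $D>0$ with
$\tau(L')=D\sigma'$ and $\tau(L'')=D\sigma''$. With $N$ as in
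Proposition~\ref{prop:embed}, put
$$L_t=N(L'+tL''),\qquad M_t=M_{L_t}.$$
Since $L_t\in\UU$, the last sentence of the theorem follows from
$o(L_t)=0$ and Lemma~\ref{lem:ambient}.

If $t\in S$, then Proposition~\ref{prop:generic}~(a) allows us to
apply Proposition~\ref{prop:embed} to $L'+tL''$. This gives (a). If
$M_t$ has a topological embedding into $W$, then
$\tau(L_t)=ND\sigma_t$ is $\beta$-admissible by
Proposition~\ref{prop:obstr}. So $t\in S$ by
Proposition~\ref{prop:generic}~(b), which gives (b).

It remains to compute a triangulation of $M_t$ from $t$. Write
$S^n=D^n\cup(S^{n-1}\times[0,1])\cup D^n$, and place the trivial
framed link so that each component meets the middle slab in a product
$S^{n-4}\times[0,1]\times D^3$. Every framed link is isotopic to one
which agrees with the trivial link near the two discs, and the sum in
$\LL$ is then given by stacking slabs. Cut each piece
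$D^{n-2}\times S^2$ of the surgery into corresponding slices
$D^{n-3}\times[0,1]\times S^2$ and two caps. We obtain
$$M_t=X_-\cup\underbrace{Y\cup\cdots\cup Y}_{t}\cup\,X_+,$$
where $Y$ comes from the slab of $NL''$ and $X_-$ contains the slab
of $NL'$. The compact smooth manifolds $X_-,Y,X_+$ do not depend on
$t$, and neither do the identifications of their boundary components
with $\#r(S^2\times S^{n-3})$. Fix a smooth triangulation of the
latter manifold and extend it over the three pieces. These are
finitely many data, and gluing produces from them a smooth
triangulation of each $M_t$.
\end{proof}

\section{Hypersurfaces of dimension at most 5}
\label{section:low}

The result of this section is a consequence of classical theorems.
We include it to show that the bound in Theorem~\ref{thm:main} is
sharp.

\begin{prop}
\label{prop:low}
For $n\le 5$ it is decidable whether a smooth, simply-connected,
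closed $n$-manifold embeds, smoothly or topologically, into
$\RR^{n+1}$.
\end{prop}

\begin{proof}
For $n=2,3$ such a manifold $M$ is a sphere. For $n=4,5$ we show that
$M$ embeds if and only if $w_2(M)=0$ and, when $n=4$, the signature
of $M$ is zero. Both conditions can be computed from a triangulation.
They are necessary, because by [AC] and [Br] an embedded $M$ may be
assumed to be bicollared, and it then bounds a compact submanifold of
$\RR^{n+1}$.

Suppose that $n=4$ and the conditions hold. The intersection form is
then a sum of hyperbolic planes, so $M$ is smoothly $h$-cobordant to
some $\#k(S^2\times S^2)$ [Wa1]. Cut $S^5$ along a standard copy of
this manifold and insert the double of the $h$-cobordism. The result
contains $M$. It is a homotopy $5$-sphere, and hence it is
diffeomorphic to $S^5$.

Suppose that $n=5$ and $w_2(M)=0$. By [Sm], $M$ is determined by
$H_2(M)$, which is a direct sum of groups $\ZZ$ and
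$\ZZ_k\oplus\ZZ_k$. The first group is realized by
$S^2\times S^3\subset\RR^6$. The complex $S^1\cup_ke^2$ embeds into
$\RR^4$, so its suspension embeds into $\RR^6$. The boundary of a
smooth regular neighborhood of the suspension is simply-connected,
and it realizes the second group by Alexander duality. A connected
sum of hypersurfaces is a hypersurface, so $M$ embeds into $\RR^6$.
\end{proof}

\begin{thebibliography}{CKMVW}

\bibitem[AC]{AC} {\bf F. D. Ancel, J. W. Cannon}, {\it The locally
flat approximation of cell-like embedding relations}, Ann. of Math.
(2) 109 (1979), 61--86.

\bibitem[Br]{Br} {\bf M. Brown}, {\it Locally flat imbeddings of
topological manifolds}, Ann. of Math. (2) 75 (1962), 331--341.

\bibitem[CFS]{CFS} {\bf D. Crowley, S. C. Ferry, M. Skopenkov},
{\it The rational classification of links of codimension $>2$}, Forum
Math. 26 (2014), 239--269; arXiv:1106.1455.

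\bibitem[CKMVW]{CKMVW} {\bf M. \v Cadek, M. Kr\v c\'al, J. Matou\v sek,
L. Vok\v r\'{\i}nek, U. Wagner}, {\it Extendability of continuous
maps is undecidable}, Discrete Comput. Geom. 51 (2014), 24--66.

\bibitem[CKV]{CKV} {\bf M. \v Cadek, M. Kr\v c\'al,
L. Vok\v r\'{\i}nek}, {\it Algorithmic solvability of the
lifting-extension problem}, Discrete Comput. Geom. 57 (2017),
915--965.

\bibitem[DWY]{DWY} {\bf F. Ding, S. Wang, J. Yao}, {\it On embedding
all $n$-manifolds into a single $(n+1)$-manifold}, Trans. Amer. Math.
Soc. 360 (2008), 6017--6030; arXiv:math/0509579.

\bibitem[FHT]{FHT} {\bf Y. F\'elix, S. Halperin, J.-C. Thomas},
{\it Rational homotopy theory}, Graduate Texts in Math. 205,
Springer-Verlag, New York, 2001.

\bibitem[GL]{GL} {\bf P. M. Gilmer, C. Livingston}, {\it On embedding
$3$-manifolds in $4$-space}, Topology 22 (1983), 241--252.

\bibitem[Ha1]{Ha1} {\bf A. Haefliger}, {\it Differentiable embeddings
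of $S^n$ in $S^{n+q}$ for $q>2$}, Ann. of Math. (2) 83 (1966),
402--436.

\bibitem[Ha2]{Ha2} {\bf A. Haefliger}, {\it Enlacements de sph\`eres
en codimension sup\'erieure \`a $2$}, Comment. Math. Helv. 41
(1966/67), 51--72.

\bibitem[HM]{HM} {\bf N. Habegger, G. Masbaum}, {\it The Kontsevich
integral and Milnor's invariants}, Topology 39 (2000), 1253--1289.

\bibitem[Ma]{Ma} {\bf Yu. V. Matiyasevich}, {\it Hilbert's tenth
problem}, MIT Press, Cambridge, MA, 1993.

\bibitem[MTW]{MTW} {\bf J. Matou\v sek, M. Tancer, U. Wagner},
{\it Hardness of embedding simplicial complexes in $\RR^d$}, J. Eur.
Math. Soc. 13 (2011), 259--295.

\bibitem[MW]{MW} {\bf F. Manin, S. Weinberger}, {\it Algorithmic
aspects of immersibility and embeddability}, arXiv:1812.09413.

\bibitem[NW]{NW} {\bf A. Nabutovsky, S. Weinberger}, {\it Algorithmic
aspects of homeomorphism problems}, Contemp. Math. 231 (1999),
245--250.

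\bibitem[Sm]{Sm} {\bf S. Smale}, {\it On the structure of
$5$-manifolds}, Ann. of Math. (2) 75 (1962), 38--46.

\bibitem[Wa1]{Wa1} {\bf C. T. C. Wall}, {\it On simply-connected
$4$-manifolds}, J. London Math. Soc. 39 (1964), 141--149.

\bibitem[Wa2]{Wa2} {\bf C. T. C. Wall}, {\it Classification problems
in differential topology. V. On certain $6$-manifolds}, Invent. Math.
1 (1966), 355--374.

\end{thebibliography}
\end{document}
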